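\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tp}{tp}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{fact}[definition]{Fact}
\newtheorem{question}[definition]{Question}
\newtheorem{claim}{Claim}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\title[Quasiminimality of orbits]{On the quasiminimality of orbits of generic polynomial vector fields}
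\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03C65, 03C48, 12H05, 32M25}

\begin{document}

\begin{abstract}
Zilber's quasiminimality problem is solved for generic nonlinear differential equations in the plane. For almost every polynomial vector field of degree $n\geq 2$ on $\C^2$ and each of its orbits $L$, every subset of $\C$ definable in $(\C,+,\cdot,L)$ is countable or cocountable. This remains true when all the orbits of all these vector fields are added at once. Moreover, $L$ is preserved by $2^{2^{\aleph_0}}$ automorphisms of the field $\C$.

The proof rests on an Ax--Schanuel theorem for these equations, in which no algebraic group is involved.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An expansion of the complex field is \emph{quasiminimal} if every subset of $\C$ definable in it with parameters is countable or cocountable. Such a structure defines neither the real line nor a disk. Zilber \cite{Zil97} conjectured that the complex exponential field is quasiminimal, and this conjecture led to the general problem of deciding which analytic objects can be added to $\C$ without losing quasiminimality. This article treats the solutions of nonlinear differential equations.

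\subsection{The quasiminimality problem for differential equations}
Consider a polynomial vector field $v=P\partial_x+Q\partial_y$ on $\C^2$. By an \emph{orbit} of $v$ we mean a maximal connected complex integral curve which is not a point, viewed as a subset of $\C^2$. It is the graph of a solution of $dy/dx=Q/P$, continued analytically in all possible ways.

\begin{question}\label{q-main}
For which vector fields $v$ is $(\C,+,\cdot,L)$ quasiminimal for every orbit $L$ of $v$? Is this the case for a generic vector field of given degree?
\end{question}

Two conjectures of Zilber are instances of this question in degree one. The graph of the exponential is an orbit of $\partial_x+y\partial_y$, and this case is open. The graph of the multivalued power $x^\lambda$ is an orbit of $x\partial_x+\lambda y\partial_y$. This case, which is the generic one in degree one, was settled by Gallinaro and Kirby \cite{GK24}. In higher degree some hypothesis on $v$ is necessary.

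\begin{example}
Let $u_1,u_2$ be a basis of periods of the Legendre elliptic curve with parameter $x$. The graph $L$ of the multivalued function $u_1'/u_1$ is an orbit of
\[
x(1-x)\partial_x+\big(\tfrac14-(1-2x)y-x(1-x)y^2\big)\partial_y .
\]
Its branches are of the form $(cu_1'+u_2')/(cu_1+u_2)$ with $c\in\PP^1(\Q)$. Take three distinct points $(x,y_1),(x,y_2),(x,y_3)$ of $L$. Then $(y_1-y_3)/(y_2-y_3)$ is a cross-ratio of three points of $\PP^1(\Q)$ and of the nonreal number $-u_2(x)/u_1(x)$. These ratios form a definable set which contains a disk and misses $\mathbb R$.
\end{example}

\subsection{State of the art}
Besides the theorem on complex powers, the known positive results are mainly of two kinds. Kirby \cite{Kir19} and Aslanyan and Kirby \cite{AK22} proved quasiminimality for the exponential and for the $j$-function after \emph{blurring}, that is, after replacing the graph by the union of its translates under a suitable countable group. Dmitrieva \cite{Dmi} proved it for Liouville-generic entire functions. In the other direction, Dembner \cite{Dem26} recently constructed an entire function for which it fails. To my knowledge, no positive answer to Question \ref{q-main} was known for a transcendental equation unrelated to an algebraic group.

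The results on powers and on blurrings use Ax--Schanuel theorems. These go back to \cite{Ax71} and are now available for principal connections \cite{BCFN}. The equations considered here carry no transverse homogeneous structure (Proposition \ref{prop-triple}), so that theory does not apply to them. Their functional transcendence was studied by Jaoui \cite{Jao21,Jao23}, who proved that they are strongly minimal and geometrically trivial. His theorems concern solutions which are functions of a common time variable, whereas Question \ref{q-main} requires each solution to have its own parametrization.

\subsection{Statement of the main results}
Call a vector field of degree $n\geq2$ \emph{very general} if its $(n+1)(n+2)$ coefficients are algebraically independent over $\Q$. Call it \emph{generic} if, in addition, all its orbits are dense in $\C^2$ for the Euclidean topology. Generic vector fields have full measure in every degree, by a theorem of Khudai-Verenov and Ilyashenko.

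\begin{fact}[{\cite{KV62}, \cite[Section 28]{IY08}}]
Let $n\geq 2$. For Lebesgue almost every polynomial vector field of degree $n$ on $\C^2$, every orbit is dense in $\C^2$.
\end{fact}

The first theorem answers the generic case of Question \ref{q-main} in every degree $n\geq 2$.

\begin{thmx}\label{thmA}
The expansion of the complex field by a predicate for each orbit of each generic vector field of degree at least two is quasiminimal.
\end{thmx}

The second one shows that these structures are as symmetric as the complex field itself, although orbits are defined by analytic continuation.

\begin{thmx}\label{thmB}
Let $(L_j)_{j\in J}$ be a countable family of orbits of generic vector fields. There is a countable subfield $K_0$ of $\C$ such that the group of field automorphisms of $\C$ which fix $K_0$ pointwise and preserve every $L_j$ acts transitively on $\C\setminus K_0$. This group has cardinality $2^{2^{\aleph_0}}$.
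\end{thmx}

Both theorems depend on the following one. Two vector fields are \emph{equivalent} if an affine automorphism of $\C^2$ takes the orbits of the first to the orbits of the second. A family of very general vector fields is \emph{reduced} if any two of its members are equal or inequivalent. The main example is a constant family.

\begin{thmx}\label{thmC}
Let $v_1,\ldots,v_r$ be a reduced family of very general vector fields.
\begin{itemize}
\item[(i)] Let $U\subset\C^m$ be a domain and let $\varphi_i:U\to\C^2$ be a nonconstant holomorphic map into an orbit of $v_i$. Assume that the pairs $(\varphi_i,v_i)$ are distinct. Then
\[
\trdeg\big(\C(\varphi_1,\ldots,\varphi_r)/\C\big)\geq r+\operatorname{rank}\, d(\varphi_1,\ldots,\varphi_r).
\]
\item[(ii)] Let $V\subset(\C^2)^r$ be an irreducible variety whose projection to any $s$ of the factors has dimension at least $s$, for $1\leq s\leq r$. Assume that $V$ lies in no diagonal $\{a_i=a_j\}$ with $i\neq j$ and $v_i=v_j$. If $L_i$ is a dense orbit of $v_i$ for each $i$, then $V\cap(L_1\times\cdots\times L_r)$ is dense in $V$.
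\end{itemize}
\end{thmx}

\subsection{Methods and organization of the paper}
After the preliminaries of Section 2, the proof has three parts.

\subsubsection*{Two rigidity properties}
Section 3 shows that a very general vector field has no transverse projective structure and no algebraic self-correspondence other than the identity. The first property is read off at a non-resonant zero lying on no invariant curve. Such zeros are used in \cite{Jao23} to exclude invariant distributions, and we use them to exclude a structure of higher order. The second property is read off along the line at infinity. For rational self-maps in place of correspondences, see the classification of Favre and Pereira \cite{FP11}.

\subsubsection*{Linear relations between one-forms}
As in \cite{Ax71}, Theorem \ref{thmC} is reduced in Section 4 to the linear independence of the one-forms which define the equations. A relation between two of them gives a correspondence. A minimal relation between more than two gives a web, whose structure equations yield a transverse projective structure. The last step, from a transverse Lie algebra to a projective structure, is a known one; see for instance \cite{LPT}.

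\subsubsection*{The proofs of Theorem A and Theorem B}
Section 5 is a back-and-forth argument with a predimension in the sense of Hrushovski \cite{Hru93}, namely that of the generic curves of \cite{CHKP02}. Three ideas are taken from the study of the exponential. We define a pregeometry by means of differentials \cite{Kir10a}. We avoid all arithmetic transcendence statements by working over a countable closed subfield \cite{BK18}. Finally, we solve equations by combining transversality with density \cite{Kir19}. In our setting a single orbit is already dense, so no blurring is needed.

\subsection{Open questions}
The argument says nothing about the structure induced on the countable field $K_0$, and so it does not determine the first-order theory.

\begin{question}
Let $v$ be generic. Is $(\C,+,\cdot,L)$ $\omega$-stable for almost every orbit $L$ of $v$?
\end{question}

Density is used only in Lemma \ref{lem-density}. It fails for the graph of the exponential, about which we prove nothing.

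\begin{question}
Can a nondense orbit of a very general vector field violate quasiminimality?
\end{question}

\section{Preliminaries}

We refer to \cite{Bru15,IY08} for the basic theory of foliations on surfaces.

\subsection{Very general vector fields}
Let $v=P\partial_x+Q\partial_y$ be very general of degree $n\geq2$ and set $\omega_v=P\,dy-Q\,dx$. A curve in $\C^2$ is \emph{invariant} if $\omega_v$ restricts to zero on it.

\begin{fact}[{\cite[Section 25]{IY08}, \cite[Theorem 4.3]{Cou11}}]\label{fact-curves}
A very general vector field has no invariant algebraic curve in $\C^2$. In particular its zeros are isolated.
\end{fact}

The references state this for $v$ outside a negligible set. Our formulation follows, since having an invariant curve of a given degree is a constructible condition defined over $\Q$.

Let $P_n,Q_n$ be the homogeneous parts of top degree and set $h(t)=Q_n(1,t)-tP_n(1,t)$. This polynomial has $n+1$ simple roots $t_0,\ldots,t_n$. In the coordinates $z=1/x$, $t=y/x$ we have
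\begin{equation}\label{eq-infinity}
\omega_v=z^{-n-1}\Big(\big(P_n(1,t)+O(z)\big)\,dt+\big(h(t)+O(z)\big)\frac{dz}{z}\Big).
\end{equation}
So the line at infinity $L_\infty$ is invariant for the foliation of $\PP^2$ defined by $v$, and its singular points are the $t_j$. Define $\lambda_0,\ldots,\lambda_n$ by
\begin{equation}\label{eq-theta}
\theta_\infty=-\frac{P_n(1,t)}{h(t)}\,dt=\sum_{j=0}^n\frac{\lambda_j\,dt}{t-t_j},\qquad\text{so that }\sum_{j=0}^n\lambda_j=1 .
\end{equation}

\begin{lemma}\label{lem-sing}
The numbers $\lambda_0,\ldots,\lambda_n$ are linearly independent over $\Q$. Every singular point of the foliation on $\PP^2$ is non-resonant: its two eigenvalues are linearly independent over $\Q$.
\end{lemma}

\begin{proof}
Every choice of distinct $t_j$ and of $\lambda_j$ with sum one comes from some pair $(P_n,Q_n)$. Hence $\lambda_1,\ldots,\lambda_n$ are algebraically independent. This proves the first assertion, and also the second at $t_j$, where the ratio of the eigenvalues is $\lambda_j$.

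Let $o\in\C^2$ be a zero of $v$. The coordinates of $o$ and the Taylor coefficients of $v$ at $o$ of orders $1$ to $n$ are $(n+1)(n+2)$ numbers. They generate a field containing the coefficients of $v$, so they are algebraically independent. Hence so are the eigenvalues at $o$.
\end{proof}

\subsection{Differentials}
From now on, $K$ denotes an algebraically closed subfield of $\C$ containing the coefficients of the vector fields under consideration. For a field extension $E/K$ and $a=(x,y)\in E^2$, write
\[
\omega_v(a)=P(a)\,dy-Q(a)\,dx\in\Omega_{E/K}.
\]
For a tower $K\subset K'\subset E$, we identify $E\otimes_{K'}\Omega_{K'/K}$ with the kernel of $\Omega_{E/K}\to\Omega_{E/K'}$.

\begin{lemma}\label{lem-nonzero}
Let $K\subset K'\subset E$. If $\omega_v(a)=0$ in $\Omega_{E/K'}$, then $a$ is algebraic over $K'$.
\end{lemma}

\begin{proof}
Otherwise the locus of $a$ over $(K')^{\alg}$ is an invariant curve. By the Nullstellensatz there is then an invariant curve over $K$, contrary to Fact \ref{fact-curves}.
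\end{proof}

\subsection{Projective triples}

\begin{definition}[see \cite{Sca97}]
A \emph{projective triple} is a triple of one-forms with $\omega_0\neq0$ and
\[
d\omega_0=\omega_0\wedge\omega_1,\qquad d\omega_1=\omega_0\wedge\omega_2,\qquad d\omega_2=\omega_1\wedge\omega_2 .
\]
\end{definition}

These are the Maurer--Cartan equations of $\mathfrak{sl}_2$. They are preserved when the triple is replaced by
\begin{equation}\label{eq-gauge}
\Big(f\omega_0,\ \omega_1-\frac{df}f,\ \frac{\omega_2}f\Big)\quad\text{or}\quad
\Big(\omega_0,\ \omega_1+g\omega_0,\ \omega_2+g\omega_1+\frac{g^2}2\omega_0-dg\Big).
\end{equation}
These operations are the gauge transformations by triangular matrices. Every composite of them is one of the first kind followed by one of the second. Hence a triple is determined within its gauge class by its first two terms.

\begin{fact}[Lie; see \cite{Hof65}]\label{fact-Lie}
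Let $\mathfrak h$ be a subalgebra of codimension one in a finite-dimensional Lie algebra $\mathfrak g$ over $K$. Then $\mathfrak h$ is the preimage of a Borel subalgebra under some homomorphism $\mathfrak g\to\mathfrak{sl}_2(K)$.
\end{fact}

\section{Two rigidity properties of very general vector fields}

\subsection{Excluding projective structures using a singularity}

\begin{proposition}\label{prop-triple}
Let $v$ be very general and let $a\in E^2$ have transcendence degree two over $K$. No multiple of $\omega_v(a)$ is the first term of a projective triple in $\Omega_{E/K}$.
\end{proposition}

\begin{proof}
Suppose that there is such a triple. We first descend it to the plane. Write $a=(x,y)$ and $p=Q/P$. Using \eqref{eq-gauge}, we may assume that $\omega_0=dy-p\,dx$ and $\omega_1=-p_y\,dx$. The second equation gives $\omega_2=-p_{yy}\,dx+g\omega_0$ for some $g\in E$, and the third becomes
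\[
\big(dg+(p_{yyy}+2p_yg)\,dx\big)\wedge\omega_0=0 .
\]
Thus $dg$ is a combination of $dx$ and $dy$, and $g$ is algebraic over $K(x,y)$. The equation is affine in $g$, so we may replace $g$ by the average of its conjugates. The triple is now rational on $\C^2$. Let $\Sigma$ be an algebraic curve containing its poles.

Let $F$ be a submersive holomorphic first integral on a flow box of $v$. A meromorphic gauge transformation brings the first two terms of the triple to $(dF,0)$. The equations then force the third term to be $\phi_F(F)\,dF$, where $\phi_F$ is a meromorphic function of one variable. This gauge transformation is holomorphic outside $\Sigma$. A pole of $\phi_F$ would therefore give a piece of orbit contained in $\Sigma$, which Fact \ref{fact-curves} forbids. So $\phi_F$ is holomorphic. If $\psi$ is a local biholomorphism with Schwarzian derivative $S\psi$, then \eqref{eq-gauge} gives
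\[
(\phi_{\psi\circ F}\circ\psi)\,(\psi')^2=\phi_F-S\psi .
\]
Hence first integrals with $\phi_F=0$ exist near every point where $v\neq0$, and they are unique up to M\"obius transformations.

Let $o$ be a zero of $v$, which exists by B\'ezout's theorem since $P_n$ and $Q_n$ are coprime. A small punctured ball around $o$ is simply connected, so one of these first integrals continues to a holomorphic map from it to $\PP^1$. By Levi's extension theorem this map is meromorphic at $o$. Write it as $f_1/f_2$ with coprime germs $f_1,f_2$, which are linearly independent over $\C$.

From $f_2v(f_1)=f_1v(f_2)$ we get a holomorphic germ $c$ such that $v(f)=cf$ for all $f\in\C f_1+\C f_2$. The lowest-order part of a nonzero such $f$ is an eigenvector of the linear part of $v$, with eigenvalue $c(o)$. In coordinates diagonalizing this linear part, distinct monomials have distinct eigenvalues by Lemma \ref{lem-sing}. So all these lowest-order parts are multiples of a single monomial. This is impossible in a two-dimensional space, where that monomial can be cancelled.
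\end{proof}

\subsection{Excluding correspondences using the line at infinity}
Let $\Gamma$ be an invariant irreducible curve of a foliation on a smooth surface. Choose a nonzero rational vector field $D$ tangent to the foliation, a rational function $s$ of order one along $\Gamma$, and a rational function $\tau$ with nonconstant restriction to $\Gamma$. The rational form
\[
\theta_\Gamma=\Big(\frac{Ds}{s\,D\tau}\Big)\Big|_\Gamma\,d\tau
\]
on $\Gamma$ does not depend on $D$ or $\tau$. Changing $s$ adds a logarithmic derivative to it. Its residues are the Camacho--Sad indices modulo $\mathbb Z$, and they are integers at the regular points of the foliation. Let $\rho(\Gamma)$ be the dimension of the $\Q$-span of these residues in $\C/\Q$.

Suppose that the foliation is pulled back by a generically finite map $\pi$, which sends $\Gamma$ onto a curve $\Gamma'$ with ramification index $e$. Then
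\begin{equation}\label{eq-pullback}
e\,\theta_\Gamma-\pi^*\theta_{\Gamma'}\ \text{ is a logarithmic derivative,}
\end{equation}
and therefore $\rho(\Gamma)=\rho(\Gamma')$. By \eqref{eq-infinity} we can take $\theta_{L_\infty}=\theta_\infty$, so $\rho(L_\infty)=n\geq2$.

\begin{proposition}\label{prop-corr}
Let $v,v'$ be very general. Let $Z\subset\C^2\times\C^2$ be an irreducible surface whose projections $\pi_1,\pi_2$ are dominant and satisfy $\pi_1^*\omega_v\wedge\pi_2^*\omega_{v'}=0$. Then $Z$ is the graph of an affine automorphism. If $v=v'$, then $Z$ is the diagonal.
\end{proposition}

\begin{proof}
Replace $Z$ by a smooth projective model on which $\pi_1,\pi_2$ are morphisms to $\PP^2$. The two foliations have the same pullback to $Z$.

\begin{claim}\label{cl1}
Every irreducible curve $\Gamma\subset Z$ is of one of three types:
\begin{itemize}
\item[(a)] both $\pi_i$ send $\Gamma$ onto noninvariant curves;
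\item[(b)] both $\pi_i$ send $\Gamma$ onto $L_\infty$;
\item[(c)] both $\pi_i$ contract $\Gamma$.
\end{itemize}
\end{claim}

\begin{proof}[Proof of the claim]
If $\pi_i(\Gamma)$ is a curve, it is invariant exactly when $\Gamma$ is. In that case it is $L_\infty$, and $\rho(\Gamma)\geq2$.

If $\pi_i$ contracts $\Gamma$, then $\Gamma$ dominates the last exceptional curve $\Gamma'$ of some sequence of point blow-ups of $\PP^2$. By Lemma \ref{lem-sing}, all singular points on $\PP^2$ are nondegenerate with ratio of eigenvalues outside $\Q_{>0}$. This property is preserved by blowing up a point, and the new exceptional curve is invariant and carries at most two singular points. The residue theorem gives $\rho(\Gamma')\leq1$. So $\Gamma$ is invariant and $\rho(\Gamma)\leq 1$. The three possibilities are thus distinguished by properties of $\Gamma$ which do not depend on $i$.
\end{proof}

In the next three claims we assume $v=v'$ and write $\omega=\omega_v$.

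\begin{claim}\label{cl2}
On a curve $\Gamma$ of type \textup{(b)}, the maps $\pi_1,\pi_2$ agree and their ramification indices $e_1,e_2$ are equal.
\end{claim}

\begin{proof}[Proof of the claim]
By \eqref{eq-pullback}, the form $e_2\pi_1^*\theta_\infty-e_1\pi_2^*\theta_\infty$ has integer residues. Fix a point of the normalization of $\Gamma$, and let $m_j$ be its multiplicity in the divisor $e_2\pi_1^*[t_j]-e_1\pi_2^*[t_j]$. Then $\sum m_j\lambda_j\in\mathbb Z$, so all the $m_j$ are equal by \eqref{eq-theta} and Lemma \ref{lem-sing}. At most two of them are nonzero and there are $n+1\geq3$ of them, so they all vanish.

Take the coordinate on $L_\infty$ which sends $t_0,t_1,t_2$ to $0,1,\infty$, and let $s_1,s_2$ be its two pullbacks to $\Gamma$. The functions $s_1^{e_2}/s_2^{e_1}$ and $(s_1-1)^{e_2}/(s_2-1)^{e_1}$ are constant, so
\[
e_2\frac{ds_1}{s_1}=e_1\frac{ds_2}{s_2},\qquad e_2\frac{ds_1}{s_1-1}=e_1\frac{ds_2}{s_2-1}.
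\]
Dividing gives $s_1=s_2$, and then $e_1=e_2$.
\end{proof}

Let $a,b\in\C(Z)^2$ be the coordinates of $\pi_1,\pi_2$, and set $u=v/(P_x+Q_y)$.

\begin{claim}\label{cl3}
There is a derivation $D$ of $\C(Z)$ such that $Da=u(a)$ and $Db=u(b)$.
\end{claim}

\begin{proof}[Proof of the claim]
Write $\pi_1^*\omega=f\,\pi_2^*\omega$. Both forms have order zero along curves of type (a). Along a curve of type (b) they have the same order $-(n+1)e_1-1$, by \eqref{eq-infinity} and Claim \ref{cl2}. So every polar curve of $f$ is contracted by $\pi_1$. The coefficients of the characteristic polynomial of $f$ over $\C(a)$ then have no poles on $\PP^2$, and $f$ is constant.

Now $u$ is the unique vector field with $i_ud\omega=\omega$, and this condition is unchanged when $\omega$ is multiplied by a constant. So the lifts of $u$ by $\pi_1$ and $\pi_2$ coincide.
\end{proof}

\begin{claim}\label{cl4}
We have $a=b$.
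\end{claim}

\begin{proof}[Proof of the claim]
Completion along a curve of type (b) embeds $\C(Z)$ in a field $\C(t)^{\alg}((x^{-1/e}))$ in such a way that $a=(x,tx)$. Call $x^mg(t)$ homogeneous of degree $m$. Expand $u=u_1+u_0+\cdots$, where the components of $u_m$ are homogeneous of degree $m$. The derivation $D$ acts termwise through this expansion. Write $w_n,w_{n-1}$ for the two highest homogeneous parts of $v$, and $\Delta$ for the divergence of $w_n$. Then
\[
u_1=w_n/\Delta,\qquad u_0\equiv w_{n-1}/\Delta \pmod{w_n}.
\]
The field $u_1$ commutes with $R=x\partial_x+y\partial_y$. The two form a frame, because $N=\det(R,w_n)=x^{n+1}h(t)$ is nonzero.

By Claim \ref{cl2}, the leading term of $b$ is $\zeta a$ with $\zeta\in\C(t)^{\alg}$ nonzero. The part of degree one of $Db=u(b)$ says that $u_1$ kills $\zeta$, so $\zeta\in\C^*$. The remainder $\xi=b-\zeta a$ satisfies
\[
D\xi-\big(u(\zeta a+\xi)-u(\zeta a)\big)=u(\zeta a)-\zeta u(a).
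\]
The right-hand side is $(1-\zeta)u_0$ plus terms of negative degree, and it vanishes if $\zeta=1$. If $\xi$ has leading term $\xi_m$, of degree $m<1$, the left-hand side is $[u_1,\xi_m]$ plus terms of degree less than $m$. Consequently, unless $\zeta=1$ and $\xi=0$, one of the following two cases occurs.

\emph{Case 1: $[u_1,\xi_m]=0$ for a nonzero $\xi_m$ of degree $m<1$.} Write $\xi_m=\alpha R+\beta u_1$. Then $w_n$ kills $\alpha$ and $\beta$, which are homogeneous of degree $m-1$. But if $w_n$ kills $x^{m-1}g(t)\neq 0$, then $dg/g=(m-1)\theta_\infty$. This form has irrational residues, so $g$ is not algebraic. This is a contradiction.

\emph{Case 2: $u_0=[u_1,\alpha R+\beta u_1]$ with $\alpha,\beta$ homogeneous of degree $-1$.} Taking determinants with $w_n$ gives
\begin{equation}\label{eq-det}
\det(w_{n-1},w_n)=N\cdot w_n(\alpha).
\end{equation}
After averaging over conjugates, we may assume that $\alpha=x^{-1}g(t)$ is rational. It has no pole along a line which is not invariant under $w_n$, since $w_n(\alpha)$ would have one too. The right-hand side of \eqref{eq-det} equals
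\[
x^{2n-1}h^2\Big(g'+g\sum_j\frac{\lambda_j}{t-t_j}\Big),
\]
and $\lambda_j\notin\mathbb Z$, so $g$ has at most simple poles at the $t_j$. Thus $N\alpha$ is a form of degree $n$, and $\alpha$ lies in a space of dimension $n+1$.

Since $P_n$ and $Q_n$ are coprime, the map $w\mapsto\det(w,w_n)$ is injective on the $2n$-dimensional space of homogeneous vector fields of degree $n-1$. So $w_{n-1}$ lies in a subspace of dimension at most $n+1<2n$, defined over the field generated by the coefficients of $w_n$. This contradicts the assumption that $v$ is very general.
\end{proof}

This proves the proposition when $v=v'$. In general, let $b'$ be a conjugate of $b$ over $\C(a)$. The locus of $(b,b')$ satisfies the hypothesis for the pair $(v',v')$, so $b'=b$. Hence $\pi_1$ is birational, and so is $\pi_2$ by symmetry. By Claim \ref{cl1}, neither $\pi_2\circ\pi_1^{-1}$ nor its inverse contracts a curve. This map is therefore an automorphism of $\PP^2$, and it preserves $L_\infty$.
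\end{proof}

\section{An Ax--Schanuel theorem for orbits}

In this section, $v_1,\ldots,v_r$ is a reduced family of very general vector fields with coefficients in $K$.

\subsection{Linear independence of the defining forms}

\begin{proposition}\label{prop-AS}
Let $E/K$ be a field extension and let $a_1,\ldots,a_r\in E^2\setminus K^2$ be such that the pairs $(a_i,v_i)$ are distinct. Assume that the $E$-span of the forms $\omega_{v_i}(a_i)$ in $\Omega_{E/K}$ contains no nonzero exact form. Then these forms are linearly independent.
\end{proposition}

\begin{proof}
We may assume that $E$ is algebraically closed. Indeed, if $f\in E^{\alg}$ has its differential in the span, then so do its conjugates and the coefficients of its minimal polynomial. Those coefficients lie in $K$, and so does $f$.

Each $a_i$ has transcendence degree two over $K$. Otherwise $\omega_{v_i}(a_i)$, which is nonzero by Lemma \ref{lem-nonzero}, would be proportional to a nonzero exact form. Next, no two of the forms are proportional. If those of index $i\neq j$ were, then $a_j$ would be algebraic over $K(a_i)$ by Lemma \ref{lem-nonzero}. Proposition \ref{prop-corr}, applied to the locus of $(a_i,a_j)$, would give $v_i=v_j$ and $a_i=a_j$.

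Suppose now that there is a linear relation and choose a minimal one. It has the form
\[
\alpha_0+\alpha_1+\cdots+\alpha_m=0,\qquad m\geq2,
\]
where the $\alpha_i$ are nonzero multiples of some of our forms and $\alpha_1,\ldots,\alpha_m$ are linearly independent. Let $W$ be their span. We show that $\alpha_1$ is the first term of a projective triple, which contradicts Proposition \ref{prop-triple}.

Each $\alpha_i$ is a multiple of a form on a surface, so $d\alpha_i=\theta_i\wedge\alpha_i$ for some $\theta_i$. Put $\theta=\theta_0$. Differentiating the relation gives $\sum_{i\geq1}(\theta_i-\theta)\wedge\alpha_i=0$. By Cartan's lemma,
\[
\theta_i=\theta+\sum_{j=1}^mc_{ij}\alpha_j\quad(1\leq i\leq m),\qquad c_{ij}=c_{ji}.
\]
Adding a multiple of $\alpha_0$ to $\theta$ shifts all the $c_{ij}$ by the same amount, so we may assume $c_{12}=0$.

Let $D$ be any $K$-derivation of $E$ on which the forms of $W$ vanish. From $dd\alpha_i=0$ we get $d\theta_i\wedge\alpha_i=0$. Contracting with $D$ yields
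\[
i_Dd\theta+\sum_j\big(Dc_{ij}+\theta(D)c_{ij}\big)\alpha_j\in E\alpha_i\qquad(1\leq i\leq m).
\]
Hence $i_Dd\theta=\sum b_j\alpha_j$, where $b_j=-Dc_{ij}-\theta(D)c_{ij}$ for every $i\neq j$. By symmetry all the $b_j$ are equal, and they vanish because $c_{12}=0$. As $D$ was arbitrary,
\begin{equation}\label{eq-cij}
dc_{ij}+c_{ij}\theta\in W\qquad(i\neq j).
\end{equation}

If $d\theta=0$ and $c_{ij}=0$ for all $i\neq j$, then $(\alpha_1,-\theta,0)$ is a projective triple and we are done. Otherwise there is $c\in E^*$ with $\theta+dc/c\in W$. When some $c_{ij}$ with $i\neq j$ is nonzero, this follows from \eqref{eq-cij}. When all of them vanish, we have $d\alpha_i=\theta\wedge\alpha_i$ and so $d\theta\wedge\alpha_i=0$ for all $i$. Then $d\theta=\kappa\,\alpha_1\wedge\alpha_2$ with $\kappa\neq0$. Differentiating gives $(d\kappa+2\kappa\theta)\wedge\alpha_1\wedge\alpha_2=0$, and we take $c=\sqrt\kappa$.

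After multiplying all the $\alpha_i$ by $c$, we can write
\[
d\alpha_i=\sum_{j<l}C^i_{jl}\,\alpha_j\wedge\alpha_l\qquad(1\leq i\leq m).
\]
Differentiating and contracting with $D$ gives $DC^i_{jl}=0$. So $dC^i_{jl}\in W$, and $C^i_{jl}\in K$ by hypothesis. The $K$-span of the $\alpha_i$ is therefore the dual of a Lie algebra $\mathfrak g$ over $K$. Since $\alpha_1\wedge d\alpha_1=0$, the kernel of $\alpha_1$ is a subalgebra of codimension one. Pulling back the Maurer--Cartan forms of $\mathfrak{sl}_2$ by the homomorphism of Fact \ref{fact-Lie} gives a projective triple whose first term is a constant multiple of $\alpha_1$.
\end{proof}

\begin{corollary}\label{cor-transverse}
Let $a_1,\ldots,a_r\in\C^2$ be such that the pairs $(a_i,v_i)$ are distinct. Assume that $\trdeg(K(a_i:i\in I)/K)\geq|I|$ for every $I\subset\{1,\ldots,r\}$. Then the forms $\omega_{v_i}(a_i)$ are linearly independent in $\Omega_{\C/K}$.
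\end{corollary}

\begin{proof}
Let $W$ be their span. The set $K'=\{f\in\C: df\in W\}$ is an algebraically closed field containing $K$. Put $I=\{i:a_i\in(K')^2\}$. The space $W$ contains $\C\otimes\Omega_{K'/K}$, whose dimension is at least $|I|$. The quotient is the span in $\Omega_{\C/K'}$ of the forms of index $i\notin I$, and it contains no nonzero exact form. By Proposition \ref{prop-AS} over $K'$, it has dimension $r-|I|$. So $\dim W\geq r$.
\end{proof}

\subsection{From transversality to existence of solutions}

\begin{lemma}\label{lem-density}
Let $V\subset(\C^2)^r$ be an irreducible variety on which the forms $\omega_{v_i}(a_i)$ are generically linearly independent. If $L_i$ is a dense orbit of $v_i$ for each $i$, then $V\cap\prod L_i$ is dense in $V$.
\end{lemma}

\begin{proof}
The smooth points of $V$ at which the forms are independent are dense in $V$. Take such a point, and a flow box $B_i$ of $v_i$ around its $i$-th coordinate with submersive first integral $F_i$. The map $(F_1,\ldots,F_r):V\cap\prod B_i\to\C^r$ is a submersion near this point, hence is open there. The set $L_i\cap B_i$ is the preimage under $F_i$ of a dense subset of $F_i(B_i)$. The lemma follows.
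\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
For (i), take $K=\C$ and $E=\C(\varphi_1,\ldots,\varphi_r)$. Let $\mathcal M$ be the field of meromorphic functions on $U$. Consider the natural $\mathcal M$-linear map from $\mathcal M\otimes\Omega_{E/\C}$ to the space of meromorphic one-forms on $U$. Its rank is that of $d(\varphi_1,\ldots,\varphi_r)$. Its kernel contains the forms $\omega_{v_i}(\varphi_i)$, and it contains $df$ for $f\in E$ only when $f$ is constant. By Proposition \ref{prop-AS}, the kernel has dimension at least $r$.

For (ii), apply Corollary \ref{cor-transverse} to a point of $V$ which is generic over a countable field of definition $K$, and conclude by Lemma \ref{lem-density}.
\end{proof}

\section{Quasiminimality of orbits}

Fix a countable family of distinct orbits $(L_j)_{j\in J}$, where $L_j$ is an orbit of a generic vector field $v_j$. Choose a representative in each equivalence class of the $v_j$, and move each $L_j$ by an affine map to an orbit of that representative. Let $k\subset\C$ be a countable algebraically closed field containing the coefficients of these affine maps and of the $v_j$. The old and new families are interdefinable over $k$. So, after discarding repetitions, we may and do assume that the family $(v_j)$ is reduced.

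A \emph{marked point} is a pair $\ell=(a,j)$ with $a\in L_j$, and we set $\omega(\ell)=\omega_{v_j}(a)$. Distinct marked points give distinct pairs $(a,v_j)$. We say that $\ell$ lies in a field $E$ if $a\in E^2$. A ring homomorphism $\tau$ with values in $\C$ \emph{respects} $\ell$ if $\tau(a)\in L_j$.

\subsection{The pregeometry}

\begin{definition}
For $X\subset\C$, let $\cl(X)$ be the set of $f\in\C$ such that, in $\Omega_{\C/k}$, the form $df$ is a linear combination of forms $dx$ with $x\in X$ and of forms $\omega(\ell)$.
\end{definition}

This operator is induced by linear span in a quotient of $\Omega_{\C/k}$, so it is a pregeometry. Its closed sets are algebraically closed fields containing $k$.

\begin{lemma}\label{lem-ccp}
The closure of a countable set is countable.
\end{lemma}

\begin{proof}
Let $X$ be countable, $K=k(X)^{\alg}$ and $f\in\cl(X)$. There is a relation $df=\sum g_i\,\omega(\ell_i)$ in $\Omega_{\C/K}$ with $\ell_i=(a_i,j_i)$, and we may take $g_i\in K(f,a_1,\ldots,a_r)$. It is then an identity between regular forms on a smooth Zariski open subset $V$ of the locus of $(f,a_1,\ldots,a_r)$ over $K$, with $V$ defined over $K$.

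Give $\C\times\prod L_{j_i}$ its intrinsic structure of second countable complex manifold. Its intersection with $V$ is a locally closed analytic subset, hence a countable union of connected submanifolds. The first coordinate is constant on each of them, so it takes countably many values. There are only countably many choices of $V$ and of the $j_i$.
\end{proof}

\subsection{Strong subfields}
Let $H$ be a countable closed set. An \emph{$H$-field} is an algebraically closed field $E$ with $H\subset E\subset\C$ and $\trdeg(E/H)<\infty$. Since $H$ is closed, Proposition \ref{prop-AS} shows that
\begin{equation}\label{eq-closed}
\text{the forms }\omega(\ell)\text{ with }\ell\text{ not in }H\text{ are linearly independent in }\Omega_{\C/H}.
\end{equation}
So the number $\nu(E)$ of marked points lying in $E$ but not in $H$ is finite, and
\[
\delta(E)=\trdeg(E/H)-\nu(E)\geq0 .
\]

\begin{definition}
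An $H$-field $E$ is \emph{strong} if $\delta(E_1)\geq\delta(E)$ for every $H$-field $E_1\supset E$.
\end{definition}

The field $H$ is strong. Every $H$-field is contained in a strong one, obtained by minimizing $\delta$. If $E$ is strong, then so is every $E_1\supset E$ with $\delta(E_1)=\delta(E)$.

\begin{lemma}\label{lem-strong}
Let $E$ be a strong $H$-field.
\begin{itemize}
\item[(i)] The forms $\omega(\ell)$ with $\ell$ not in $E$ are linearly independent in $\Omega_{\C/E}$.
\item[(ii)] A finite tuple $b$ lies in $\cl(E)$ if and only if it lies in an $H$-field $E_1\supset E$ with $\delta(E_1)=\delta(E)$.
\item[(iii)] If $x\notin\cl(E)$, then $E(x)^{\alg}$ is strong and has the same marked points as $E$.
\end{itemize}
\end{lemma}

\begin{proof}
(i). Since $E$ is strong, any $s$ distinct marked points outside $E$ have transcendence degree at least $s$ over $E$. Apply Corollary \ref{cor-transverse}.

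(ii). If $\delta(E_1)=\delta(E)$, then by (i) the forms of the new marked points of $E_1$ are a basis of $\Omega_{E_1/E}$. So $E_1\subset\cl(E)$.

Conversely, let $E_2$ be a strong $H$-field containing $E(b)$, and put $E_1=E_2\cap\cl(E)$. For $f\in E_1$, write $df$ in $\Omega_{\C/E}$ as a combination of forms $\omega(\ell)$ with $\ell$ not in $E$. By (i) for $E_2$, only marked points of $E_2$ occur. By \eqref{eq-closed} for the closed set $\cl(E)$, only marked points of $\cl(E)$ occur. So the forms of the new marked points of $E_1$ span $\Omega_{E_1/E}$. This gives $\delta(E_1)\leq\delta(E)$, and equality holds because $E$ is strong.

(iii). By (ii), every $H$-field containing $E(x)$ has $\delta\geq\delta(E)+1$. Both assertions follow.
\end{proof}

\subsection{The back-and-forth system}
Let $\mathcal S$ be the set of field isomorphisms $\sigma:E\to E'$ over $k$ such that, for some countable closed sets $H$ and $H'=\sigma(H)$:
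\begin{itemize}
\item $E$ is a strong $H$-field and $E'$ is a strong $H'$-field;
\item $a\in L_j$ if and only if $\sigma(a)\in L_j$, for all $a\in E^2$ and $j\in J$.
\end{itemize}
This set is closed under taking inverses. Lemma \ref{lem-strong}(iii) gives the first way of extending its elements.

\begin{lemma}\label{lem-generic}
Let $\sigma:E\to E'$ be in $\mathcal S$, and let $x\notin\cl(E)$ and $x'\notin\cl(E')$. Every field isomorphism $E(x)^{\alg}\to E'(x')^{\alg}$ extending $\sigma$ is in $\mathcal S$.\qed
\end{lemma}

For elements of $\cl(E)$, Lemma \ref{lem-density} will provide solutions of the relevant equations, but these solutions must also be generic. The next lemma reduces genericity to finitely many inequations.

\begin{lemma}\label{lem-special}
Let $\sigma:E\to E'$ be in $\mathcal S$ and let $b$ be a finite tuple in $\cl(E)$. There are distinct marked points $\ell_1,\ldots,\ell_r$ outside $E$, and a finitely generated $E$-algebra $A\subset\C$ containing $b$ and their coordinates, with the following property. Every homomorphism $\tau:A\to\C$ which extends $\sigma$ and respects the $\ell_i$ extends to an element of $\mathcal S$.
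\end{lemma}

\begin{proof}
Take $E_1$ as in Lemma \ref{lem-strong}(ii), and let $\ell_1,\ldots,\ell_r$ be its marked points outside $E$. Then $\trdeg(E_1/E)=r$, the $\omega(\ell_i)$ are a basis of $\Omega_{E_1/E}$, and $E_1$ is algebraic over $E(\ell_1,\ldots,\ell_r)$.

Let $\eta_1,\ldots,\eta_N$ be a basis of $\Omega_{E/H}$ whose first $\nu=\nu(E)$ members are the forms of the marked points of $E$ outside $H$. For each $i$, choose a coordinate $f_i$ of $\ell_i$ which is not in $H$. In $\Omega_{E_1/H}$ we can write
\begin{equation}\label{eq-df}
df_i=\sum_{l=1}^rg_{il}\,\omega(\ell_l)+\sum_{s=1}^Nh_{is}\,\eta_s .
\end{equation}
As $f_i\notin H=\cl(H)$, there is an index $s(i)>\nu$ with $h_{i,s(i)}\neq0$.

Choose a finitely generated $E$-algebra $A\subset E_1$ containing $b$, the coordinates of the $\ell_i$ and the coefficients in \eqref{eq-df}. Enlarge it so that:
\begin{itemize}
\item the relations \eqref{eq-df} hold in $\Omega_{A/H}$;
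\item each $h_{i,s(i)}$ is a unit;
\item whenever $(a,j)$ and $(a',j)$ are distinct marked points of $E_1$ outside $H$, some coordinate of $a-a'$ is a unit.
\end{itemize}
These are finitely many conditions.

Let $\tau$ be as in the statement. The forms $\sigma(\eta_s)$ with $s>\nu$ are linearly independent in $\Omega_{\C/H'}$ modulo the span of all the $\omega(\ell)$. Indeed, by Lemma \ref{lem-strong}(i) for $E'$, a relation could involve only marked points of $E'$, whose nonzero forms are $\sigma(\eta_1),\ldots,\sigma(\eta_\nu)$. Applying $\tau$ to \eqref{eq-df} therefore gives $d\tau(f_i)\neq0$ in $\Omega_{\C/H'}$. So $\tau(\ell_i)$ is not in $H'$. By the third condition on $A$, the $\tau(\ell_i)$ are then $r$ distinct marked points outside $E'$.

Since $E'$ is strong, $\tau(A)$ has transcendence degree at least $r$ over $E'$. Hence $\tau$ is injective, and it extends to an isomorphism of $E_1$ onto an $H'$-field $E_1'$. Any further marked point of $E_1'$ outside $E'$ would give $\delta(E_1')<\delta(E')$. So there is none, $\delta(E_1')=\delta(E')$, and $E_1'$ is strong. The extension belongs to $\mathcal S$.
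\end{proof}

\begin{proposition}\label{prop-bf}
For every $\sigma\in\mathcal S$ and $x\in\C$, some extension of $\sigma$ in $\mathcal S$ has $x$ in its domain. Consequently, the elements of $\mathcal S$ are partial elementary maps of $(\C,+,\cdot,(L_j)_{j\in J})$.
\end{proposition}

\begin{proof}
If $x\notin\cl(E)$, apply Lemma \ref{lem-generic}; a suitable $x'$ exists by Lemma \ref{lem-ccp}.

If $x\in\cl(E)$, apply Lemma \ref{lem-special} with $b=x$, and write $\ell_i=(a_i,j_i)$. Let $V$ be the locus of $(a_1,\ldots,a_r)$ over $E$. By Lemma \ref{lem-strong}(i), the forms $\omega_{v_{j_i}}(a_i)$ are generically independent on $V$. They are defined over $k$, so the same holds on the conjugate variety $V^\sigma$. By Chevalley's theorem, the images of $(a_1,\ldots,a_r)$ under the homomorphisms $A\to\C$ extending $\sigma$ contain a nonempty Zariski open subset of $V^\sigma$. This subset meets $\prod L_{j_i}$ by Lemma \ref{lem-density}. So one of these homomorphisms respects all the $\ell_i$, and it extends to an element of $\mathcal S$.

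Since $\mathcal S$ is closed under inverses, it is a back-and-forth system of partial isomorphisms. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
A formula mentions finitely many orbits, so we may place ourselves in the setting of this section. By Lemma \ref{lem-ccp}, its parameters lie in a countable closed set $H$. The identity of $H$ is in $\mathcal S$. By Lemma \ref{lem-generic} and Proposition \ref{prop-bf}, all the elements of $\C\setminus H$ have the same type over $H$. So a subset of $\C$ definable over $H$ either lies in $H$ or contains $\C\setminus H$.
\end{proof}

\subsection{Automorphisms preserving the orbits}
We use the following consequence of Zilber's theory of excellence.

\begin{fact}[{\cite[Theorem 2.3 and Proposition 6.2]{BHHKK14}, \cite[Theorem 3.3]{Kir10b}}]\label{fact-qps}
Let $M$ be a structure in a countable language, equipped with a pregeometry $\cl$. Write $\tp$ for quantifier-free types, and assume the following.
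\begin{itemize}
\item[(1)] Whether $a\in\cl(b)$ depends only on $\tp(a,b)$.
\item[(2)] $M$ has infinite dimension, and closures of finite sets are countable.
\item[(3)] If $H,H'$ are enumerated countable closed sets with $\tp(H)=\tp(H')$, and $a\notin H$, $a'\notin H'$, then $\tp(H,a)=\tp(H',a')$.
\item[(4)] If $H,H'$ are countable closed or empty, $b,b'$ are finite tuples with $\tp(H,b)=\tp(H',b')$, and $a\in\cl(H,b)$, then $\tp(H,b,a)=\tp(H',b',a')$ for some $a'$.
\end{itemize}
Then every bijection between two bases of $M$ extends to an automorphism of $M$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $K_0=\cl(\emptyset)$. Add to the language a relation symbol for every formula with parameters in $K_0$, so that $\tp$ is the complete type over $K_0$. In (4), the case of the empty set is then the case $H=H'=K_0$. Condition (2) follows from Lemma \ref{lem-ccp}. Condition (3) follows from Lemma \ref{lem-generic} and Proposition \ref{prop-bf}.

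Suppose that $\tp(H,b)=\tp(H',b')$, and extend the corresponding map to an elementary map $\epsilon:H(b)^{\alg}\to H'(b')^{\alg}$. Let $A\subset\C$ be a finitely generated algebra over a subfield $E$ of $H(b)^{\alg}$, containing $b$ and the coordinates of finitely many marked points. Then
\begin{itemize}
\item[$(*)$] some homomorphism $A\to\C$ extends $\epsilon|_E$, sends $b$ to $b'$ and respects these marked points.
\end{itemize}
Indeed, $A$ is finitely presented, so the corresponding statement with the identity in place of $\epsilon$ is a true existential formula with parameters in the domain of $\epsilon$.

A $\cl$-dependence over $H$ between entries of $b$ is a linear relation between their differentials and finitely many forms $\omega(\ell)$, in which one of the differentials has coefficient one. It already holds in $\Omega_{A/H}$ for some finitely generated $H$-algebra $A$. By $(*)$, the same dependence holds for $b'$. This argument is symmetric in $b$ and $b'$, and it proves (1).

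Now choose a basis $c$ of $b$ over $H$ and put $E=H(c)^{\alg}$. We have just seen that $\epsilon(c)$ is independent over $H'$, so $\epsilon|_E\in\mathcal S$ by Lemma \ref{lem-generic}. Since $b$ lies in $\cl(E)$, Lemma \ref{lem-special} and $(*)$ give an extension of $\epsilon|_E$ in $\mathcal S$ which sends $b$ to $b'$. Proposition \ref{prop-bf} then gives (4).

So Fact \ref{fact-qps} applies. Every element of $\C\setminus K_0$ belongs to a basis, which gives transitivity. By Lemma \ref{lem-ccp}, a basis has cardinality $2^{\aleph_0}$, so its permutations give $2^{2^{\aleph_0}}$ automorphisms.
\end{proof}

\end{document}
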